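\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newcommand{\qed}{\hspace*{\fill}\rule{3mm}{3mm}\par\medskip}
\newcommand{\Pf}{\noindent{\em Proof.} }
\newcommand{\hd}[1]{\medskip\noindent{\bf #1}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}

\begin{document}
\title{Curvature Estimates for the Ricci Flow\\ from a Single Ball}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper is about pointwise curvature bounds for the Ricci flow
\begin{equation}
\frac{\partial g}{\partial t}=-2Ric
\end{equation}
in terms of the critical integral $\int|Rm|^{n/2}$. Ye \cite{Ye} proved three such bounds. Each needs a second hypothesis besides the smallness of an integral: $\kappa$-noncollapsedness in his Theorem A, smallness on all smaller balls in his Theorem B, and a lower bound for the Ricci curvature in his Theorem C. We show that smallness on one ball, measured against the volume of that ball, is enough. For complete solutions it is even enough at the initial time. The reason is a volume comparison theorem at the critical exponent, which holds on every Riemannian manifold.

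\hd{Notations} Manifolds are connected, have no boundary, and have dimension $n\ge3$. We put $q=n/2$. The closed geodesic ball is $B(x,r)$, its volume is $V(x,r)$, and
\[
\Theta(x,r)=r^2\left(\frac1{V(x,r)}\int_{B(x,r)}|Rm|^{q}\,d\vol\right)^{1/q}.
\]
This quantity is scale invariant. A subscript, as in $d_t$, $B_t$, $V_t$, $\Theta_t$, refers to the metric $g(t)$. The letters $C,c,C_0,c_0,\epsilon_0$ denote positive constants depending only on $n$, of which $C$ and $c$ may change from line to line.

\hd{Theorem A} {\it There are $\epsilon_0$ and $C_0$ with the following property. Let $g(t)$ be a smooth, possibly incomplete, solution of the Ricci flow on $M\times[0,T)$. Suppose that for each $t$ the ball $B_t(x_0,r_0)$ is compact and $\Theta_t(x_0,r_0)\le\epsilon_0$. Then
\begin{equation}\label{A}
|Rm|(x,t)\le C_0\left(\frac1t+\frac1{r_0^2}\right)\sup_{0\le s\le t}\Theta_s(x_0,r_0)
\end{equation}
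whenever $0<t<T$ and $d_t(x_0,x)\le r_0/2$.}\medskip

This is \cite[Theorem C]{Ye} without the Ricci bound, and it asks of one ball what \cite[Theorem B]{Ye} asks of all subballs. In contrast to \cite[Theorem A]{Ye}, no noncollapsing is assumed and the constants are dimensional. For closed solutions and $t\ge r_0^2$, the volume bounds behind (\ref{A}) can also be drawn from Bamler's entropy estimates \cite{Ba}. These require a global solution with a past of length $r_0^2$.

The next two results assume smallness only at time zero.

\hd{Theorem B} {\it There are $\epsilon_0$, $C_0$ and, for each $\kappa>0$, a constant $T_0=T_0(n,\kappa)>0$ with the following property. Let $g(t)$, $t\in[0,T]$, be a complete solution with bounded curvature. If $\Theta_0(x_0,r_0)\le\epsilon\le\epsilon_0$ and $V_0(x_0,r_0)\ge\kappa r_0^n$, then
\[
|Rm|(x,t)\le C_0\left(\frac\epsilon t+\frac1{r_0^2}\right)
\]
whenever $d_0(x_0,x)\le r_0/2$ and $0<t\le\min\{T,T_0r_0^2\}$.}

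\hd{Theorem C} {\it There are $\epsilon_0$, $c_0$ and $C_0$ with the following property. Let $(M,g)$ be complete, and suppose that for some $r_0>0$ we have $\Theta(x,r_0)\le\epsilon\le\epsilon_0$ for all $x$. Then there is a complete Ricci flow on $M\times[0,c_0r_0^2]$ with $g(0)=g$ and
\[
|Rm|\le C_0\epsilon/t,\qquad d_0-\sqrt t\le d_t\le2d_0+2\sqrt t .
\]}

\hd{Corollary C1} {\it If a solution on a closed manifold has maximal existence time $T<\infty$, then $\max_x\Theta_t(x,r)>\epsilon_0$ for every $t<T$ and every $r$ with $c_0r^2\ge T-t$.}

\hd{Corollary C2} {\it There is $\delta=\delta(n)>0$ such that a closed Riemannian manifold with
\[
\operatorname{diam}(M)^n\int_M|Rm|^{n/2}\le\delta\vol(M)
\]
is diffeomorphic to an infranil manifold.}

\hd{Corollary C3} {\it There is $\delta=\delta(n)>0$ such that a complete Riemannian manifold with $v_\infty=\limsup_{r\to\infty}r^{-n}V(x_0,r)>0$, $\int_M|Rm|^{n/2}<\infty$ and $\int_M|Rm|^{n/2}\le\delta v_\infty$ is diffeomorphic to $\mathbb R^n$.}\medskip

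Ricci flows from metrics with small $L^{n/2}$ curvature have been constructed in \cite{CCL,CHL,CM1,CM2,CWY,LL,Ma}. All of these works assume control of a Sobolev constant, of the entropy, or of the Ricci curvature. The closest local result is that of M.-C. Lee and T.-K. Lee \cite{LL}. It assumes a Sobolev inequality and an upper volume bound at all scales, and its constants depend on both. Corollary C3 replaces these two assumptions in their diffeomorphism theorem by $v_\infty>0$. Corollary C2 extends the Gromov--Ruh theorem \cite{Gr,Ru}. It was known for exponents $p>n/2$ \cite{DPW}, and for $p=n/2$ under an additional lower bound on the Ricci curvature \cite[Theorems C and C$'$]{CWY}.

All these results rest on the following inequality, which has no smallness hypothesis.

\hd{Theorem D} {\it Let $B(x_0,R)$ be a compact ball in a Riemannian manifold. If $d(x_0,x)+r\le\frac9{10}R$, then
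\begin{equation}\label{D}
\frac{V(x_0,R)}{R^n}\le C_0\left(\frac{V(x,r)}{r^n}+\int_{B(x_0,R)}|Rm|^{n/2}\right).
\end{equation}}

Absorbing the last term, we see that if $\Theta(x_0,R)\le\epsilon_0$, then all these balls satisfy
\begin{equation}\label{inherit}
\frac{V(x,r)}{r^n}\ge c\,\frac{V(x_0,R)}{R^n},\qquad\Theta(x,r)\le C\,\Theta(x_0,R).
\end{equation}
Letting $r\to0$ in (\ref{D}) gives $V(x_0,R)\le CR^n(1+\int|Rm|^{n/2})$. So the upper volume bounds assumed in \cite{LL,Ma} are automatic, as was asked there. Volume comparison under $L^p$ curvature bounds with $p>n/2$ is due to Petersen and Wei \cite{PW}. At the critical exponent, Euclidean volume growth was known under further hypotheses, such as a Sobolev inequality together with a curvature equation or decay condition; see \cite{TV,Ca}.

To prove Theorem D we smooth the metric by a local Ricci flow, away from the balls on which $\Theta$ is large (Sections 2 and 3). The flow is built by the restarting method of Hochard \cite{Ho} and Simon--Topping \cite{ST2}, which \cite{LL} also uses, but our estimates need no Sobolev inequality. We then study the distance from these balls (Section 4). Where volume grows at nearly the Euclidean rate, the level sets close up to almost round space forms, much as the annuli do in \cite{TV}. Their fundamental groups then prevent the volume ratio from drifting.

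Appendix A lists the standard estimates (A1)--(A6) that we use. The examples in Appendix B show that the exponent $n/2$ and the normalization by volume cannot be weakened, and that $T_0$ must depend on $\kappa$. We do not decide whether (\ref{A}) holds for complete solutions when smallness is known only at the time $t$.

\section{Two Integral Estimates}

In this section $a_0=a_0(n)>0$ is a small constant, and $g(t)$ is a Ricci flow which is smooth near $B_0(x,r)\times[0,T]$, the ball being compact. The function $\Psi$ in the first lemma is modeled on supersolutions for semilinear heat equations, cf.\ \cite{RS}.

\begin{lem}\label{energy}
If $|Rm|\le A/t$ on $B_0(x,r)\times(0,T]$, where $A\le a_0$ and $T\le cr^2$, then for all $t\le T$
\[
\int_{B_0(x,r/2)}|Rm|^q\,d\vol_t\le C\left(\Theta_0(x,r)+\frac{AT}{r^2}\right)^q\frac{V_0(x,r)}{r^n}.
\]
\end{lem}
\Pf Assume $r=1$ and $A>0$. Put $\lambda=AT$ and $u=(|Rm|^2+\lambda^2)^{1/2}$. Then $tu\le2A$. By the evolution equation of $Rm$ and Kato's inequality there is $k=k(n)$ with $(\partial_t-\Delta)u\le ku^2$ and $|R|\le ku$. Set
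\[
\Psi=u^q-(q+1)k\,t\,u^{q+1}.
\]
Since $q>1$ and $tu\le2a_0$ is small, $\Psi$ is a convex function of $u$ in the relevant range, with $0\le\Psi_u\le qu^{q-1}$ and $\frac12u^q\le\Psi\le u^q$. Therefore
\[
(\partial_t-\Delta)\Psi\le qku^{q+1}-(q+1)ku^{q+1}\le R\Psi .
\]
Thus, for compactly supported $\phi\ge0$,
\begin{equation}\label{dual}
\frac d{dt}\int\Psi\phi\,d\vol_t\le\int\Psi\,(\partial_t+\Delta)\phi\,d\vol_t .
\end{equation}

For $t_j=2^{-j}T$, mollify $d_0(x,\cdot)$ at scale $\sqrt{t_j}$ in the metric $g(t_j)$, and interpolate linearly in $t$. By (A3), (A4) and Shi's estimates, this gives a function $\psi$ on $B_0(x,\frac9{10})\times(0,T]$ with
\[
|\psi-d_0(x,\cdot)|\le C\sqrt t,\qquad|\nabla\psi|\le C,\qquad|\partial_t\psi|+|\Delta\psi|\le C/\sqrt t .
\]
Let $\zeta=(\frac45-\psi-t^{1/4})_+$, $N=2n+3$ and $X(t)=\int\Psi\zeta^Nd\vol_t$. For small $T$, the support of $\zeta$ lies in $B_0(x,\frac45)$, we have $\zeta\ge\frac15$ on $B_0(x,\frac12)$, and
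\[
(\partial_t+\Delta)\zeta^N\le-\tfrac N8t^{-3/4}\zeta^{N-1}+C\zeta^{N-2}\le Ct^{3(N-2)/4}\,1_{\{\zeta>0\}} .
\]
On $\{\zeta(t)>0\}$ we have $\zeta(t/2)\ge t^{1/4}/10$, and the volume forms at times $t$ and $t/2$ are comparable. Hence $\vol_t\{\zeta(t)>0\}\le Ct^{-N/4}\lambda^{-q}X(t/2)$. Since $\Psi\le(2A/t)^q$, (\ref{dual}) yields
\[
X'(t)\le Ct^{(N-3)/2-q}\,T^{-q}X(t/2)\le CX(t/2).
\]
The function $X$ is bounded. So for small $T$ we obtain $\sup X\le2\int_{B_0(x,1)}u^q\,d\vol_0$, which proves the lemma.\qed

Put $\omega(y,t)=t^{-q}V_t(y,\sqrt t)$. Suppose that $|Rm|\le a_0/t$ on $B_0(y,3\sqrt T)\times(0,T]$. For $t/2\le t'\le t\le T$, the flow equation and the Bishop--Gromov theorem give $\omega(y,t)\le(1+Ca_0)\omega(y,t')$. Iterating, we get
\begin{equation}\label{omega}
\omega(y,t)\ge c\,(t/T)^{1/4}\,\omega(y,T)\qquad(0<t\le T).
\end{equation}

\begin{lem}\label{distort}
Let $|Rm|\le a_0/t$ on $B_0(x,r)\times(0,T]$, where $T\le(r/100)^2$. Suppose that for some $\theta\le c$
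\[
\int_{B_0(x,r/2)}|Rm|^q\,d\vol_t\le\theta^q\,\omega(y,T)\qquad\text{for all }t\le T,\ y\in B_0(x,r/2).
\]
Then $T|Rm|(x,T)\le C\theta$. Moreover, for $y\in B_0(x,\sqrt T)$ and $S=B_0(x,\sqrt T)$,
\[
d_T(x,y)\le d_0(x,y)+C\theta\sqrt T,\qquad|\vol_T(S)-\vol_0(S)|\le C\theta\vol_T(S).
\]
\end{lem}
\Pf For $z\in B_0(x,r/3)$, (A2) and (\ref{omega}) give
\begin{equation}\label{mv}
|Rm|^q(z,t)\le\frac{C\,(T/t)^{1/4}}{t^{q+1}\,\omega(z,T)}\int_{t/2}^t\int_{B_t(z,\sqrt t)}|Rm|^q\,d\vol_{t'}\,dt' .
\end{equation}
This implies the first assertion.

As long as $l(t)=d_t(x,y)\le r/4$, a minimal $g(t)$-geodesic $\gamma$ from $x$ to $y$ lies in $B_0(x,r/3)$ by (A4). The points of $\gamma$ within distance $\sqrt t$ of a given point have total length at most $2\sqrt t$. Integrating (\ref{mv}) along $\gamma$, we find
\[
\int_\gamma|Rm|^q\le C\theta^qt^{1/2-q}(T/t)^{1/4}.
\]
By H\"older's inequality, the upper right derivative of $l^{1/q}$ is at most $C\theta\,T^{1/(2n)}t^{1/(2n)-1}$. Hence $l(t)^{1/q}\le l(0)^{1/q}+C\theta T^{1/n}$. For small $\theta$ this keeps $l$ below $r/4$, and the distance estimate follows.

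Finally, H\"older's inequality gives
\[
\Big|\frac d{dt}\vol_t(S)^{1/q}\Big|\le C\theta\,\omega(x,T)^{1/q}\le\frac{C\theta}T\vol_T(S)^{1/q},
\]
where we used $S\supset B_T(x,\sqrt T/2)$. Integrate over $[0,T]$.\qed

\section{Local Smoothing}

Let $\alpha$ and $\Lambda$ be the constants of (A5). Given $a\le a_0$, put $a'=\alpha a/(4\Lambda)$.

\hd{Definition} A point $(x,t)$ of a Ricci flow is {\it tame} if
\[
|Rm|(x,t)\le\frac{a'}t,\qquad B_0(x,\sqrt t)\subset B_t(x,2\sqrt t),\qquad\frac12\le\frac{\vol_t(B_0(x,\sqrt t))}{V_0(x,\sqrt t)}\le2 .
\]

\begin{lem}\label{improve}
There are dimensional constants $L_1\ge100$, $a$ and $\epsilon_1$ with the following property. Let $r=L_1\sqrt T$, let $B_0(x,10r)$ be compact, and let $|Rm|\le A/t$ on $B_0(x,10r)\times(0,T]$, where $A\le a$. Suppose that $\Theta_0(x,r)\le\epsilon\le\epsilon_1$ and that all points of $B_0(x,r)\times\{T/2\}$ are tame. Then $(x,T)$ is tame,
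\begin{equation}\label{half}
T|Rm|(x,T)\le C\epsilon+A/2,
\end{equation}
and $d_T(x,y)\le d_0(x,y)+C(\epsilon+A)\sqrt T$ for $y\in B_0(x,\sqrt T)$.
\end{lem}
\Pf We require $aL_1^2\le1$. The constants in the following argument then depend on neither $a$ nor $L_1$.

Put $t=T/2$ and choose a maximal set $\{z_i\}\subset B_0(x,r)$ with mutual $d_0$-distances greater than $\sqrt t$. By (A4) the balls $B_t(z_i,\sqrt t/4)$ are disjoint. Tameness along minimal $g(0)$-geodesics shows that they lie in $B_t(x,3r)$. Tameness and the Bishop--Gromov theorem give, for each $y\in B_0(x,r/2)$,
\[
V_0(x,r)\le2\sum_iV_t(z_i,2\sqrt t)\le CV_t(x,3r)\le CV_t(y,5r)\le Cr^n\omega(y,T).
\]
So by Lemma \ref{energy}, Lemma \ref{distort} applies with $\theta=C(\epsilon+AL_1^{-2})$. In particular $T|Rm|(x,T)\le C'(\epsilon+AL_1^{-2})$ with $C'=C'(n)$. Choose $L_1$ so large that Lemma \ref{energy} is applicable and $C'L_1^{-2}\le\alpha/(8\Lambda)$. Then choose $a$ small, and finally $\epsilon_1$ small with $C'\epsilon_1\le a'/2$. All assertions follow from Lemma \ref{distort}.\qed

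For the rest of this section, $(M,g)$ is complete, $\rho\ge0$ is a $1$-Lipschitz function with compact support, and
\begin{equation}\label{morrey}
\Theta(x,r)\le\epsilon\le\epsilon_1\qquad\text{whenever }0<r<\rho(x).
\end{equation}
We write $\cP(L)=\{(x,t):L\sqrt t<\rho(x)\}$.

\begin{prop}\label{pyramid}
(1) There are $L=L(n)$ and a Ricci flow on $\cP(L/2)$ with $g(0)=g$ and $|Rm|\le a/t$, such that all points of $\cP(L)$ with $t>0$ are tame. On $\cP(4L)$ it satisfies
\begin{equation}\label{decay}
t|Rm|(x,t)\le C\big(\epsilon+e^{-c\rho(x)/\sqrt t}\big).
\end{equation}
(2) Suppose also that $V(x,r)\ge\kappa r^n$ for $r<\rho(x)$. Then every complete Ricci flow with bounded curvature starting from $g$ has these properties while it is defined, with $L=L(n,\kappa)$.
\end{prop}
\Pf In case (1), start the flow near the support of $\rho$ by (A5). In both cases, smoothness gives $t_0>0$ such that all points of $\operatorname{supp}\rho\times(0,t_0]$ are tame. Put
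\[
t_k=(1+\vartheta)^kt_0,\quad U_k=\{\rho>L_0\sqrt{t_k}\},\quad U_k^*=\{\rho>(L_0+L_2)\sqrt{t_k}\}.
\]
Here $L_2=10/\sqrt{a'}$, the number $\vartheta\in(0,1]$ is chosen below, and $L_0(\sqrt{1+\vartheta}-1)=L_2+20L_1$.

Assume inductively that $U_k\times(0,t_k]$ is tame. We claim that the flow exists on $U_k^*\times[0,t_{k+1}]$ and satisfies $|Rm|\le a/t$ there.

In case (1) take $\vartheta=1$, and apply (A5) to $(U_k,g(t_k))$ with $\varrho^2=t_k/a'$. By (A4), the initial metric is unchanged on $U_k^*$. The new flow lasts for a time at least $t_k$ and has $|Rm|\le\Lambda a'/t_k\le a/t$.

In case (2) let $x\in U_k^*$ and $y\in B_{t_k}(x,\sqrt{t_k})$. Tameness gives $V_{t_k}(y,\sqrt{t_k})\ge c\kappa t_k^{q}$. By (A6), $|Rm|(y,t)\le C(n,\kappa)/t_k$ for $t_k\le t\le(1+c(n,\kappa))t_k$. Shi's estimates, applied from time $t_k/2$, bound the time derivative of $|Rm|$ at $x$ by $C(n,\kappa)t_k^{-2}$. So $|Rm|(x,t)\le2a'/t_k\le a/t$ on $[t_k,t_{k+1}]$ if $\vartheta=\vartheta(n,\kappa)$ is small. This proves the claim.

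For $x\in U_{k+1}$ and $T\in(t_k,t_{k+1}]$ we have $B_0(x,10L_1\sqrt T)\subset U_k^*$ and $T/2\le t_k$. By Lemma \ref{improve}, $(x,T)$ is tame. This completes the induction, and we take $L=4L_0$.

For $(x,t)\in\cP(4L)$, let $A_i$ be the supremum of $t'|Rm|(\cdot,t')$ on $B_0(x,10iL_1\sqrt t)\times(0,t]$. By (\ref{half}), $A_i\le C\epsilon+A_{i+1}/2$ as long as $10(i+1)L_1\sqrt t\le\rho(x)/2$. Iteration gives (\ref{decay}).\qed

We now assemble the time slices into one metric.

\begin{prop}\label{smooth}
For each $0<\eta\le\frac1{200}$ there are $\epsilon,s>0$, depending only on $n$ and $\eta$, such that (\ref{morrey}) implies the following. There is a smooth metric $h$ on $\Omega=\{\rho>0\}$ with these properties.

(i) $|\nabla^jRm_h|\le\eta\rho^{-2-j}$ for $0\le j\le10$.

(ii) $d(y,z)\le(1+\eta)d_h(y,z)+\eta\rho(y)$. If $y$ and $z$ are joined in $\Omega$ by a path of $g$-length $l$, then $d_h(y,z)\le(1+\eta)l+\eta\rho(y)$.

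(iii) $c\vol_g(\Omega)\le\vol_h(\Omega)\le C\vol_g(\Omega)$, and $\vol_h(B_h(x,s\rho(x)/2))\le3V(x,\rho(x))$.
\end{prop}
\Pf Let $s$ be small and $\epsilon=s^{20}$. By (\ref{decay}), the flow of Proposition \ref{pyramid}(1) satisfies $t|Rm|\le C\epsilon$ wherever $\sqrt t\le100s\rho$.

For $k\in\mathbb Z$ put $t_k=(2^ks)^2$. On $\{2^{k-3}<\rho<2^{k+3}\}$, mollify $\rho$ at scale $\sqrt{t_k}$ in the metric $g(t_k)$. By (A3) and (A4), normalized bump functions of these mollifications form a partition of unity $\{\phi_k\}$ on $\Omega$, with $\phi_k$ supported in $\{2^{k-2}<\rho<2^{k+2}\}$ and $|\nabla^j\phi_k|\le C_jt_k^{-j/2}$. Define $h=\sum_k\phi_k\,g(t_k)$.

Fix $x\in\Omega$ and put $t=(s\rho(x))^2$. Near $x$ only times $t_k$ comparable to $t$ occur. By Shi's estimates,
\[
|\nabla^j(h-g(t))|+t|\nabla^jRm_{g(t)}|\le C_j\epsilon\,t^{-j/2}\quad\text{on }B(x,10\sqrt t).
\]
Thus $|\nabla^jRm_h|\le Cs^{18-j}\rho^{-2-j}$ for $j\le10$, which gives (i).

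Lemma \ref{improve} and (A4), both with $A=C\epsilon$, give
\[
|d_h(x,y)-d(x,y)|\le C\sqrt{\epsilon t}\quad\text{on }B(x,\sqrt t)\supset B_h(x,\sqrt t/2).
\]
To obtain (ii), cut a path into successive pieces of length $s\rho/2$, with $\rho$ evaluated at the start of each piece. A full piece causes a relative error at most $C\sqrt\epsilon$. The last piece causes an error at most $C\sqrt\epsilon(\rho(y)+2l)$, where $l$ is the length of the path.

By tameness, the $g$-volume and the $h$-volume of $W_x=B(x,s\rho(x))$ agree up to a factor $3$. Cover $\Omega$ by such balls so that the concentric balls of one fifth the radius are disjoint. The Bishop--Gromov theorem for $h$ shows that the cover has bounded overlap. This gives (iii).\qed

\section{Proof of Theorem D}

We may assume that $R=1$ and, after changing $g$ outside the ball, that $g$ is complete. Write $B(x_*,r_*)$ for the small ball in (\ref{D}). We may assume that $r_*$ is less than a dimensional constant, since the remaining case follows from this one. Put $b=(1-d(x_0,\cdot))_+$ and $\Omega=\{b>0\}$.

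Let $\eta$ be a small dimensional constant, to be chosen in Steps 4 and 5, and take $\epsilon$ and $s$ from Proposition \ref{smooth}. In this section $C$ and $c$ are independent of $\eta$, while $C_\eta$ may depend on it.

\hd{Step 1. The bad balls} Call $B(y,r)$ {\it bad} if $r\le b(y)$ and $\Theta(y,r)>\epsilon$, or if it is $B(x_*,r_*)$. Since $Rm$ is bounded on $B(x_0,1)$, the radii of bad balls have a positive lower bound. Sort the bad balls into dyadic classes by radius. Starting from the smallest class, select in each class a maximal family of balls disjoint from each other and from those already selected. We obtain finitely many disjoint bad balls $B(y_i,r_i)$, such that each bad ball $B(y,r)$ meets one with $r_i\le2r$. By disjointness,
\begin{equation}\label{E}
\cE:=\sum_i\frac{V(y_i,r_i)}{r_i^n}\le\frac{V(x_*,r_*)}{r_*^n}+\epsilon^{-q}\int_{B(x_0,1)}|Rm|^q .
\end{equation}
Define
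\[
\rho_1=\min_i\,(d(\cdot,y_i)+r_i),\qquad\rho=\min\{\rho_1/5,\,b\}.
\]
The center of a bad ball of radius $r$ has $\rho\le r$. Hence (\ref{morrey}) holds. Disjointness also gives $\rho(y_i)=r_i/5$. Let $h$ be the metric on $\Omega$ from Proposition \ref{smooth}. By (iii) of that proposition and (\ref{E}), it suffices to prove
\begin{equation}\label{goal}
\vol_h(\Omega)\le C_\eta\cE .
\end{equation}
From now on derivatives, curvatures and volumes refer to $h$, and (i)--(iii) refer to Proposition \ref{smooth}. Put
\[
D=\min_i\big(d_h(\cdot,y_i)^2+r_i^2\big)^{1/2},\qquad f=\tfrac12D^2,\qquad\beta=\inf_{y\in\Omega}\,(d_h(\cdot,y)+b(y)).
\]
Both $D$ and $\beta$ are $1$-Lipschitz for $h$. By (ii), $b/2\le\beta\le b$ and $\rho_1\le2D$ everywhere, and $D\le2\rho_1$ where $\rho_1<b$. Consequently
\[
|\nabla^jRm|\le C\eta D^{-2-j}\quad(j\le10)\qquad\text{on }\{D\le\beta/10\}.
\]

Let $x\in G:=\{D<\beta/20\}$, and let $i$ realize $D(x)$. There is a minimal unit speed geodesic $\gamma$ from $y_i$ to $x$. It lies in $\{D\le\beta/10\}$ and satisfies $D(\gamma(t))\ge t$. So $|Rm|(\gamma(t))\le C\eta t^{-2}$. The second variation formula, with fields that grow linearly along $\gamma$, gives
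\begin{equation}\label{hess}
\nabla^2f\le(1+\eta')h\quad\text{on }G,\qquad\eta'=C\eta,
\end{equation}
in the barrier sense. In the same way, the polar volume density along $\gamma$, divided by $t^{(n-1)(1+\eta')}$, is nonincreasing.

Define
\[
dm=D^{-n}d\vol_h,\qquad\varsigma=1-|\nabla D|^2,\qquad d\nu=(n(1+\eta')-\Delta f)\,dm .
\]
By (\ref{hess}), $f$ is locally semiconcave and $\nu$ is a nonnegative Radon measure on $G$. Almost everywhere on the set where $i$ realizes $D$, we have $\varsigma=r_i^2/D^2$. Integrate over this set in polar coordinates at $y_i$, comparing the density with its values on $B_h(y_i,sr_i/10)$. The radial integral converges at infinity because $(n-1)(1+\eta')<n+1$. With (iii) we obtain
\begin{equation}\label{source}
\int_G\varsigma\,dm\le C_\eta\cE .
\end{equation}
For Lipschitz functions $\phi$ with compact support in $G$, integration by parts gives
\begin{equation}\label{parts}
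\int\phi\,d\nu=\int\langle\nabla\phi,\nabla f\rangle\,dm+n\int\phi\,(\eta'+\varsigma)\,dm .
\end{equation}

\hd{Step 2. The defect measure} Let $\hat B(x,r)$ denote the balls of the metric $\hat h=D^{-2}h$, whose volume measure is $m$. On $G$, the functions $\log D$ and $\log(D/\beta)$ have $\hat h$-gradients of length at most $1$ and $2$. So we can fix a universal $\sigma\le\frac1{100}$ such that $\hat B(x,200)$ is a compact subset of $G$ whenever $D(x)\le\sigma\beta(x)$. By the Bishop--Gromov theorem, any two $\hat h$-balls centered in $\hat B(x,50)$, with radii between $\frac1{100}$ and $100$, have comparable $m$-measures.

Fix $r\in(0,1]$ and put
\[
\beta_r=\min\{\beta,r\},\qquad\chi=\min\{1,\log^+(\sigma\beta_r/D)\},
\]
\[
U=\{\chi>0\},\qquad\cT=\cT_r=\{0<\chi<1\}.
\]
Since $D\ge\min_ir_i$, the set $U$ is relatively compact in $G$. Our aim in Steps 2--4 is
\begin{equation}\label{tube}
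m(\cT_r)\le C_\eta\cE .
\end{equation}
Introduce the finite measure $\mu$ and the function $\lambda$ on $U$ by
\[
\mu=\chi\,\nu+(\varsigma1_U+1_{\cT})\,m,\qquad\lambda(x)=\frac{\mu(\hat B(x,40))}{m(\hat B(x,1))}.
\]

Mollifying $D$ as in (A3), choose a partition of unity $\{\phi_k\}$ near $\overline U$, with $\phi_k$ supported in $\{2^{k-2}<D<2^{k+2}\}$ and $|\nabla^j\phi_k|\le C2^{-jk}$ for $j\le2$. Set $F=\sum_k\phi_kS_{2^k/100}f$, with $S$ as in (A3), and
\[
\xi=|\nabla^2F-h|+D^{-2}|F-f|+D^{-2}\big||\nabla F|^2-2F\big| .
\]

\hd{Claim 1} {\it Suppose that $\chi>\frac12$ on $\hat B(x,1)$ and that
\[
\delta:=\eta+\mu(\hat B(x,1))/m(\hat B(x,1))\le1 .
\]
Then on $\hat B(x,\frac1{100})$ we have $\xi\le C\delta$, and $|\nabla F-\nabla f|\le C\delta D$ almost everywhere.}\medskip

Rescale so that $D(x)=1$, and lift to the ball $\{|v|<\frac1{10}\}$ in $T_xM$. There $h$ is $C\eta$-close to the Euclidean metric in $C^2$. By (\ref{hess}), the function $\frac12(1+C\eta)|v|^2-f$ is convex. Its Euclidean Laplacian is at most $C\nu+C\eta$, so by (A1) its Hessian has total mass at most $C\delta$. By the Poincar\'e inequality it is $C\delta$-close to an affine function in $L^1$. By convexity it is then $C\delta$-close in the Lipschitz norm on $\{|v|<\frac1{20}\}$. Thus, in that norm,
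\[
f=\tfrac12|v-v_0|^2+k+O(\delta)
\]
with constants $v_0$ and $k$. Averaging the identity $2f-|\nabla f|^2=D^2\varsigma$ and using (A1) gives $k=O(\delta)$. The Euclidean mollifier in (A3) reproduces quadratic polynomials. Hence $F=\frac12|v-v_0|^2+O(\delta)$ in $C^2$ on $\{|v|<\frac1{40}\}$. This proves the claim.

\hd{Step 3. Necks} Fix a small $\xi_0=\xi_0(n)$ and write $F=\frac12e^{2\tau}$ where $F>0$. Where $\xi<\xi_0$, the numbers $De^{-\tau}$ and $|\nabla\tau|_{\hat h}$ are within $\frac1{100}$ of $1$. By the Gauss equation, the level sets of $F$ there have sectional curvatures
\begin{equation}\label{pinch}
e^{-2\tau}(1+O(\xi+\eta)).
\end{equation}
A {\it leaf} is a compact component $\Sigma$ of a level set of $F$ such that each $y\in\Sigma$ has $\xi(y)<\xi_0$ and $\chi>\frac12$ on $\hat B(y,1)$.

Since $n-1\ge2$, Myers' theorem shows that a leaf has $\hat h$-diameter at most $5$ and finite fundamental group. Apply Klingenberg's injectivity radius estimate \cite[Chapter 5]{CE} to its universal cover, which is strictly quarter-pinched. The volume comparisons of G\"unther and Bishop then give
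\begin{equation}\label{area}
e^{-(n-1)\tau}\vol(\Sigma)=v(\Sigma)\big(1+O(\eta+\max_\Sigma\xi)\big),\qquad v(\Sigma):=\frac{\vol(S^{n-1})}{|\pi_1(\Sigma)|}.
\end{equation}

The conditions defining a leaf are open. By the gradient flow of $F$, the union $\cN\subset U$ of all leaves is open, and each component of $\cN$ is a product $\Sigma\times(\tau^-,\tau^+)$, which we call a {\it neck}. The number $v=v(\Sigma)$ is constant along a neck. The push-forward by $\tau$ of the measure $m$ on a neck is comparable to $v\,d\tau$.

Consider the flux through the leaf $\Sigma_\tau$, with unit normal ${\bf n}=\nabla F/|\nabla F|$:
\[
\Phi(\tau)=\int_{\Sigma_\tau}D^{-n}\langle\nabla f,{\bf n}\rangle .
\]
We always have $|\Phi|\le Cv$. When $\lambda$ is small at some point of $\Sigma_\tau$, Claim 1 applies at all points of $\Sigma_\tau$. So (\ref{area}) gives, for almost every $\tau$,
\begin{equation}\label{flux}
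|\Phi(\tau)-v|\le Cv\,\big(\eta+\inf_{\Sigma_\tau}\lambda\big).
\end{equation}

\hd{Claim 2} {\it We have $\lambda\ge c$ on $U\setminus(\cN\cup\cT)$, and on the part $\{\tau<\tau^-+1\}$ of each neck. On the intersection of a neck with $\cT$ we have $\tau\ge\tau^+-1$.}\medskip

Let $x\notin\cN$ satisfy $\chi(x)\ge\frac12$. We show that
\begin{equation}\label{loss}
\mu(\hat B(x,31))\ge c\,m(\hat B(x,1)).
\end{equation}
If $\hat B(x,30)$ contains a point with $\chi=\frac12$, then the $\hat h$-ball of radius $\frac1{10}$ about that point lies in $\cT$, and (\ref{loss}) follows. Otherwise $\chi>\frac12$ on $\hat B(x,30)$. If (\ref{loss}) failed for a sufficiently small $c$, Claim 1 would give $\xi<\xi_0$ on $\hat B(x,20)$. In the level set through $x$, the intrinsic ball of radius $4e^{\tau(x)}$ about $x$ would be compact and would satisfy (\ref{pinch}). By Myers' argument it would be a whole component, and hence a leaf. This contradicts $x\notin\cN$.

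The first assertion follows from (\ref{loss}). For the second, follow the gradient line of $F$ down to the boundary of the neck. Within $\hat h$-distance $2$ it reaches a point to which (\ref{loss}) applies. For the third, follow the gradient line upward. If $\tau$ could increase by $1$ within the neck, then $\log(D/\beta_r)$ would increase by more than $\frac34$, and $\chi$ would fall below $\frac12$. This is impossible on a leaf, and the claim is proved.

\hd{Step 4. Proof of (\ref{tube})} For $K\ge8$ define
\[
w=\exp\big(-K^{-1}\min\{\tau-\tau^-,\tau^+-\tau\}\big)\ \text{ on each neck},\qquad w=1\ \text{ off }\cN .
\]
Then $\log w$ is $2/K$-Lipschitz for $\hat h$. Fubini's theorem gives
\begin{equation}\label{fub}
\int_Uw\lambda\,dm\le C\int w\,d\mu .
\end{equation}
The integral of $w\,dm$ over a neck is at most $CK$ times the integral over its part $\{\tau<\tau^-+1\}$. Hence Claim 2 and (\ref{fub}) give
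\begin{equation}\label{mass}
\int_Uw\,dm\le CK\int w\,d\mu .
\end{equation}
On each neck $\int w'(\tau)\,d\tau=0$, so the constant $v$ contributes nothing to $\int w'\Phi\,d\tau$. By the coarea formula and (\ref{flux}),
\begin{equation}\label{cancel}
\int\langle\nabla w,\nabla f\rangle\,dm=\sum_{\rm necks}\int w'(\tau)(\Phi(\tau)-v)\,d\tau\le\frac CK\int_Uw(\eta+\lambda)\,dm .
\end{equation}

Now take $\phi=\chi w$ in (\ref{parts}). On $\cT$ we have
\[
\langle\nabla\chi,\nabla f\rangle\le\sigma-|\nabla D|^2\le-\tfrac12+\varsigma,\qquad(1-\chi)|\langle\nabla w,\nabla f\rangle|\le\tfrac14w .
\]
It follows that
\[
\frac14\int w\,d\mu\le\int\langle\nabla w,\nabla f\rangle\,dm+C\eta\int_Uw\,dm+C\int_U\varsigma\,dm .
\]
By (\ref{source}) and (\ref{fub})--(\ref{cancel}), the right side is at most
\[
C\Big(\frac1K+K\eta\Big)\int w\,d\mu+C_\eta\cE .
\]
Choosing first $K$ large and then $\eta$ small, we conclude that $\int w\,d\mu\le C_\eta\cE$. By Claim 2, $w\ge e^{-1}$ on $\cT$. This proves (\ref{tube}).

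The sets $\cT_r$ with $r=e^{-j/2}$, $j\ge0$, cover $\{D<\sigma\beta\}$, and $D\le r$ on $\cT_r$. Summing, we obtain
\begin{equation}\label{tubevol}
\vol_h\{D<\sigma\beta\}\le C_\eta\cE .
\end{equation}

\hd{Step 5. Proof of (\ref{goal})} Put $c_1=\sigma/100$ and $Z=\{x\in\Omega:\rho\le c_1b\}$. Since $\rho(x_*)\le r_*$ and $b(x_*)\ge\frac1{10}$, we may assume $x_*\in Z$. Let $Z_\Gamma$ be the closed $\Gamma$-neighborhood of $Z$ in the metric $\rho^{-2}h$. By (ii),
\[
Z_{1/100}\subset\{\rho\le2c_1b\}\subset\{D<\sigma\beta\}.
\]
By (i), (ii) and the Bishop--Gromov theorem, the $h$-volume of a $\rho^{-2}h$-ball of radius $\Gamma+1$ is at most $C(n,\Gamma)$ times that of the concentric ball of radius $\frac1{300}$. Using a maximal $\frac1{100}$-separated subset of $Z$, we deduce from (\ref{tubevol}) that
\begin{equation}\label{Z}
\vol_h(Z_\Gamma)\le C(n,\Gamma)\,C_\eta\cE .
\end{equation}

Let $H\ge10$ and $u_0=1/(10H)$. A point with $b\ge u_0$ is joined to $x_*$, through $x_0$, by a path of $g$-length at most $2$ on which $b\ge u_0$. Until this path meets $Z$, we have $\rho\ge c_1u_0$ on it. By (ii), applied to short pieces of the path, $\{b\ge u_0\}\subset Z_\Gamma$ for some $\Gamma=\Gamma(H)$. We take $\Gamma\ge8H/c_1$.

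It remains to treat the layers $\mathcal A(u)=\{u<b\le2u\}$ with $u\le u_0$. Choose a finite subset of $\{b\ge4Hu\}$ which is $u/100$-dense for $d_h$, and let $p$ be the $h$-distance from it. If $\eta\le1/(100H)$, then (ii) gives
\[
|p+b-4Hu|\le u/4\qquad\text{on }\{0<b\le4Hu\}.
\]
So on $\mathcal A(u)$ the values of $p$ lie in $[4Hu-\frac94u,\,4Hu-\frac34u]$. Each $x\in\mathcal A(u)$ is reached by a geodesic realizing $p(x)$, and this geodesic stays in the compact set $\{b\ge u/2\}$.

If $x\notin Z_\Gamma$, the geodesic cannot meet $Z$, by the choice of $\Gamma$. Along it we then have $\rho\ge c_1u/2$, and so $|Rm|\le(Hu)^{-2}$ if $\eta\le(c_1/2H)^2$. Therefore the polar volume density at $x$ is at most $C$ times its value at any point of the geodesic with $\frac32Hu\le p\le\frac52Hu$. Here $C$ is independent of $H$. Integrating over the Voronoi cells of the finite set, we get
\[
\vol_h(\mathcal A(u)\setminus Z_\Gamma)\le\frac CH\vol_h\{Hu\le b\le3Hu\}.
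\]
Summing over $u=2^{-j}u_0$ gives
\[
\vol_h(\Omega)\le\vol_h(Z_\Gamma)+\frac CH\vol_h(\Omega).
\]
By (iii), $\vol_h(\Omega)$ is finite. Choose $H$ so that $C/H\le\frac12$, and then fix $\eta$ to meet all the requirements above. Now (\ref{Z}) gives (\ref{goal}).\qed

\section{Proof of Theorem A}

As in \cite{Ye}, we select a point in the manner of Perelman \cite{P}. Assume $r_0=1$, fix $t_1\in(0,T)$, and put $\epsilon=\sup_{t\le t_1}\Theta_t(x_0,1)$. By (\ref{inherit}),
\begin{equation}\label{allballs}
\Theta_t(x,r)\le C\epsilon\qquad\text{if }t\le t_1\text{ and }d_t(x_0,x)+r\le\tfrac9{10}.
\end{equation}
On the compact set $\{t\le t_1,\ d_t(x_0,x)\le\frac34\}$ define
\[
P(x,t)=\min\{\sqrt t,\ \tfrac34-d_t(x_0,x)\}.
\]

\hd{Claim} {\it Let $0<r\le\bar P=P(\bar x,\bar t)$, and suppose that $|Rm|\le16r^{-2}$ on $\{P\ge\bar P/4\}$. Then $|Rm|(\bar x,\bar t)\le C\epsilon r^{-2}$.}\medskip

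Let $t$ decrease from $\bar t$ to $\bar t-cr^2$. As long as $d_t(x_0,\bar x)\le d_{\bar t}(x_0,\bar x)+\bar P/4$, the balls $B_t(x_0,r/4)$ and $B_t(\bar x,r/4)$ lie in $\{P\ge\bar P/2\}$. Then \cite[Lemma 8.3(b)]{P} gives $\partial_td_t(x_0,\bar x)\ge-C/r$. For small $c$ the condition therefore persists on the whole interval.

Let $r'$ be a small dimensional multiple of $r$. For $t\in[\bar t-r'^2,\bar t]$, the curvature bound gives
\[
B_{\bar t}(\bar x,r')\subset B_t(\bar x,2r'),\qquad V_t(\bar x,2r')\le CV_{\bar t}(\bar x,r').
\]
So (A2) and (\ref{allballs}) yield
\[
|Rm|(\bar x,\bar t)\le Cr^{-2}\sup_{\bar t-r'^2\le t\le\bar t}\Theta_t(\bar x,2r')\le C\epsilon r^{-2},
\]
which proves the claim.

Let $P^2|Rm|$ attain its maximum at $(\bar x,\bar t)$. If the maximum is at least $1$, the claim applies with $r=|Rm|(\bar x,\bar t)^{-1/2}$ and gives $1\le C\epsilon$. This is false for small $\epsilon_0$. Hence $|Rm|\le P^{-2}$ everywhere. The claim now applies at each point with $r=P$, and gives $|Rm|\le C\epsilon P^{-2}$. At $t=t_1$ this is (\ref{A}).\qed

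\section{Proofs of Theorem B and Theorem C}

\hd{Proof of Theorem B} Assume $r_0=1$ and put $\rho=(\frac45-d_0(x_0,\cdot))_+$. By (\ref{inherit}), $\Theta_0(x,r)\le C\epsilon$ and $V_0(x,r)\ge c\kappa r^n$ whenever $r<\rho(x)$. So Proposition \ref{pyramid}(2) applies. On $B_0(x_0,\frac12)$ we have $\rho\ge\frac3{10}$. Thus for $t\le T_0(n,\kappa)$, (\ref{decay}) gives $t|Rm|\le C(\epsilon+e^{-c/\sqrt t})\le C(\epsilon+t)$ there.\qed

\hd{Proof of Theorem C} Assume $r_0=1$. By (\ref{inherit}), $\Theta(x,r)\le C\epsilon$ for all $x$ and all $r\le\frac9{10}$. Fix a point $x_0$ and apply Proposition \ref{pyramid}(1) with $\rho_j=\min\{\frac12,(j-d(x_0,\cdot))_+\}$. We obtain flows on an exhaustion of $M$, all defined on a common interval $[0,c_0]$ and satisfying $|Rm|\le a/t$. By Chen's local curvature estimate \cite[Corollary 3.2]{Ch} and Shi's estimates up to the initial time, a subsequence converges smoothly on compact subsets of $M\times[0,c_0]$, as in \cite{LT}.

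All points of the limit with $t>0$ are tame. The bound $d_t\ge d_0-\sqrt t$, and hence completeness, follows from (A4). The bound $d_t\le2d_0+2\sqrt t$ follows from tameness along a minimal $g(0)$-geodesic. Finally, let $A=\sup t|Rm|\le a$. For small $c_0$, (\ref{half}) applies at every point and gives $A\le C\epsilon+A/2$.\qed

\hd{Proofs of the corollaries} Corollary C1 follows from Theorem C, applied to $g(t)$, and the uniqueness of the Ricci flow on closed manifolds.

For Corollary C2 take $r_0=\operatorname{diam}(M)$, so that $B(x,r_0)=M$. The metric $g(c_0r_0^2)$ of Theorem C satisfies $\operatorname{diam}^2\max|Rm|\le C\delta^{2/n}$. A closed manifold on which this quantity is below a dimensional constant is infranil \cite{Gr,Ru}.

For Corollary C3, Theorem D gives $v_\infty\le C_0(r^{-n}V(x,r)+\int_M|Rm|^q)$ for all $x$ and $r$. Hence $v_\infty$ is finite, $V(x,r)\ge cv_\infty r^n$, and $\Theta(x,r)\le C\delta^{2/n}$. Let $r_0\to\infty$ in Theorem C and pass to a limit as above. We obtain a complete flow on $[0,\infty)$ with $|Rm|\le C\delta^{2/n}/t$, all of whose points are tame. So $V_t(x,\sqrt t)\ge cv_\infty t^q$, and the injectivity radius is at least $c(n,v_\infty)\sqrt t$ by \cite{CGT}. Huang and Peng \cite[Theorem 1.1]{HP} show that a manifold is diffeomorphic to $\mathbb R^n$ if it carries a complete immortal flow with $t|Rm|$ below a dimensional constant and injectivity radius at least a fixed multiple of $\sqrt t$.\qed

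\vspace{5mm}
\noindent{\bf\Large Appendices}
\appendix

\section{Standard Estimates}

We use Shi's estimates \cite{Sh} in the following form. If $|Rm|\le Ar^{-2}$, $A\le1$, on a compact backward parabolic neighborhood of size $r$, then $|\nabla^jRm|\le C_jAr^{-2-j}$ at its base point.

\hd{(A1) Local covers} Let $B(x,r)$ be compact with $|Rm|\le r^{-2}$ on it. Then $\exp_x$ is an immersion on the ball $\tilde B(r)\subset T_xM$. For each measure $\nu\ge0$ and each $r'\le r/3$,
\[
r'^{-n}(\exp_x^*\nu)(\tilde B(r'))\le C\,\nu(B(x,r'))/V(x,r').
\]
Indeed, for $y,z\in B(x,r')$, lifting a path from $y$ through $x$ to $z$ shows that $y$ has no more preimages in $\tilde B(r')$ than $z$ has in $\tilde B(3r')$, cf.\ \cite{CGT}. Integration over $z$ bounds the number of preimages of $y$ by $Cr'^n/V(x,r')$.

\hd{(A2) Mean value inequality} Let $B_t(x,r)$ be compact, and let $|Rm|\le r^{-2}$ on $B_t(x,r)\times[t-r^2,t]$. Then
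\[
|Rm|^q(x,t)\le\frac C{r^2V_t(x,r)}\int_{t-r^2}^t\int_{B_t(x,r)}|Rm|^q\,d\vol_{t'}\,dt' .
\]
To see this, lift the flow by the exponential map of $g(t)$. The lifted metrics are uniformly equivalent to the Euclidean metric. Apply Moser's estimate \cite[Theorem 2.1]{Ye} to $(\partial_t-\Delta)|Rm|\le Cr^{-2}|Rm|$, and then use (A1).

\hd{(A3) Mollification} Fix a smooth radial function $\varphi$ on $\mathbb R^n$, supported in $\{|v|<\frac1{100}\}$, with $\int\varphi=1$ and $\int\varphi|v|^2=0$. The Greene--Wu convolution is
\[
S_ru(x)=\int_{T_xM}\varphi(v)\,u(\exp_x(rv))\,dv .
\]
Let $B(x,r)$ be compact with $|\nabla^iRm|\le C_ir^{-2-i}$ on it. On the local cover, $S_r$ is an integral operator with a smooth kernel, and it preserves constants. Hence, for $j\ge1$,
\[
|S_ru-u|(x)+r^j|\nabla^jS_ru|(x)\le C_j\operatorname{osc}_{B(x,r)}u .
\]
For $j\le2$, bounds with $i\le10$ suffice. If $r=1$ and $|\nabla^iRm|\le\eta$ for $i\le10$, then in normal coordinates the kernel is $C\eta$-close in $C^2$ to the Euclidean one.

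\hd{(A4) Shrinking balls} \cite[Corollary 3.3]{ST1} If $B_0(x,r)$ is compact and $|Rm|\le A/t$ on it, then $B_t(x,r-C\sqrt{At})\subset B_0(x,r)$. We take $a_0$ so small that $C\sqrt{a_0}\le\frac14$.

\hd{(A5) Local existence} \cite{Ho}, \cite[Proposition 4.2]{LT} There are dimensional constants $\alpha\le1<\Lambda$ with the following property. If a possibly incomplete manifold $(N,h_0)$ has $|Rm|\le\varrho^{-2}$, then there is a Ricci flow $h(t)$ on $N\times[0,\alpha\varrho^2]$ with $|Rm|\le\Lambda\varrho^{-2}$, such that $h(0)=h_0$ on $\{x:B_{h_0}(x,\varrho)\Subset N\}$.

\hd{(A6) Pseudolocality} \cite[Theorem 10.3]{P}, \cite{Lu} For $\kappa>0$ there is $e=e(n,\kappa)>0$ with the following property. If a complete flow with bounded curvature has $|Rm|(\cdot,0)\le r^{-2}$ on $B_0(x,r)$ and $V_0(x,r)\ge\kappa r^n$, then $|Rm|(x,t)\le(er)^{-2}$ for all times $t\le(er)^2$ at which it is defined.

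\section{Examples}

\hd{The exponent} For even $n\ge4$, the Ricci-flat metrics of Eguchi--Hanson and Calabi are static, nonflat solutions with Euclidean volume growth and $|Rm|=O(d^{-n-2})$. For $1\le p<n/2$, the $L^p$ analogue of $\Theta(x_0,r_0)$ tends to zero as $r_0\to\infty$. So Theorem A fails with $L^p$ in place of $L^{n/2}$, and also with $Ric$ in place of $Rm$. In every dimension, the connected sum of a flat torus with a very small copy of any closed manifold shows that Corollary C2 fails for $p<n/2$.

\hd{The volume factor} Consider the product of a shrinking round $S^{n-1}$ with a circle of length $l$, up to a fixed time close to extinction. As $l\to0$, both $\int_{B_t(x_0,1)}|Rm|^{n/2}$ and $V_t(x_0,1)$ are comparable to $l$. So the hypothesis of Theorem A cannot be weakened to $\int|Rm|^{n/2}\le\delta\,(r_0^{-n}V_t(x_0,r_0))^\gamma$ for any $\gamma<1$ and $\delta>0$.

\hd{The life span} The following example is well known, cf.\ \cite{Lu}. Cap off a flat cylinder of length $4$ and circumference $l$ to obtain a convex two-sphere of area $O(l)$, and take the product with $\mathbb R^{n-2}$. At a point $x_0$ in the middle we have $\Theta_0(x_0,1)=0$. Yet the curvature blows up everywhere at a time $O(l)$. So $T_0$ in Theorem B must depend on $\kappa$, and the hypothesis of Theorem A cannot be restricted to $t=0$.

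\end{document}
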